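\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\PP}{PP}
\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[A cycle-valued Mari\~no-Vafa formula]{A Cycle-Valued Mari\~no-Vafa Formula
for Spectral Curves of Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Mari\~no-Vafa formula from $\bC^3$ to every tame spectral curve, and
from integrals to cohomology classes of all degrees on $\Mbar_{g,n}$. This covers the
generic mirror curve of every toric Calabi-Yau $3$-orbifold. The formula is built from
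rubber classes and $\lambda_g$. The proof combines virtual localization with a
locality property of double ramification cycles.
\end{abstract}

\maketitle

\section{Introduction}

Write $\lambda_j$ for the Chern classes of the Hodge bundle on $\Mbar_{g,n}$ and
$\psi_i$ for the cotangent classes, and put
$\Lambda_g^\vee(u)=\sum_j(-1)^j\lambda_ju^{g-j}$. For weights $u,w$ with $t=u+w$, and
positive integers $\mu=(\mu_1,\dots,\mu_n)$ with sum $|\mu|$, consider the class
\begin{equation}\label{C}
C_g(\mu)=\Big(\frac{uw}{t}\Big)^{g-1+n}\,
\frac{\Lambda_g^\vee(u)\Lambda_g^\vee(w)\Lambda_g^\vee(-t)}{(-uwt)^g}
\prod_{i=1}^n\binom{\mu_it/u}{\mu_i}\frac1{u-\mu_i\psi_i}.
\end{equation}
When $g=0$ and $n\le2$, we read $\prod_i(u-\mu_i\psi_i)^{-1}$ as the number
$u^{3-2n}|\mu|^{n-3}$. A family of classes $F_g(\mu)$, equivariant under permutations
of the markings, is recorded by the \emph{connected series}
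$$
F=\sum_{g\ge0,\ n\ge1}\frac1{n!}\sum_\mu F_g(\mu)\,p_{\mu_1}\cdots p_{\mu_n}.
$$
Replacing $F_g(\mu)$ by $\hbar^{2g-2+n}\int_{\Mbar_{g,n}}F_g(\mu)$ gives a numerical
series $\deg F$. For $t=1$ and $\tau=w/u$, the Mari\~no-Vafa formula is
\begin{equation}\label{MV}
\exp(\deg C)=\sum_\nu
\frac{e^{(\tau+\frac12)\kappa_\nu\hbar/2}}
{\prod_{\square\in\nu}2\sinh(h(\square)\hbar/2)}\,s_\nu(p).
\end{equation}
Here $s_\nu$ is the Schur function, $h(\square)$ is the hook length, and
$\kappa_\nu=\sum_i\nu_i(\nu_i-2i+1)$. The normalization of \cite{LLZ1} is obtained by
setting $\hbar=\sqrt{-1}\lambda$ and multiplying $p_d$ by $\sqrt{-1}^{\,d}$.

Formula (\ref{MV}) was conjectured in \cite{MV}. It was proved by Liu, Liu and Zhou
\cite{LLZ1} and by Okounkov and Pandharipande \cite{OP1}. There are extensions to two
and three partitions \cite{LLZ2,LLLZ,MOOP}, to certain cyclic orbifolds \cite{RZ,Zon},
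and to weights which violate the Calabi-Yau condition \cite{MOOP,OP3,GPS}. The series
$\deg C$ is also computed by topological recursion on a sphere with three punctures.
From that point of view (\ref{MV}) is a case of $x$-$y$ duality
\cite{Hoc,ABDKS1,ABDKS2}, which holds for general spectral curves. All these results
evaluate integrals. We prove a formula for the entire cohomology class, and we prove
it for spectral curves of any genus. To state it we need some notation.

\medskip

By a \emph{spectral curve} we mean a compact connected Riemann surface $\Sigma$, its
fundamental bidifferential $B$ normalized on chosen $A$-cycles, and two meromorphic
$1$-forms $dx$, $dy$ such that:
\begin{itemize}
\item the zeros of $dx$ are simple, and $dy$ is holomorphic and nonzero at them;
\item at a chosen point $o$, both forms have simple poles, with residues $u$ and $1$
respectively.
\end{itemize}
Let $P$ be the set of zeros of $dx$. Let $Q$ consist of the zeros of $dy$ and the
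poles of $dx$ or $dy$, omitting the points where both forms have simple poles. We call
the curve \emph{tame} if each point of $Q$ is of one of two types:
\begin{itemize}
\item[$(+)$] a simple pole of $dx$ at which $dy$ is holomorphic and nonzero;
\item[$(-)$] a simple zero of $dy$ at which $dx$ is holomorphic.
\end{itemize}
Near $o$ we use the coordinates $z=e^y$ and $X=e^{x/u}=z+O(z^2)$, and we put
$$
\phi=uy-x,\qquad
B_0=\frac{dz_1dz_2}{(z_1-z_2)^2}=\frac{dy_1dy_2}{4\sinh^2((y_1-y_2)/2)}.
$$

The graph sum of Givental and Eynard \cite{Eyn,DOSS}, taken without integrating over
moduli, attaches to a spectral curve forms $V_{g,n}$ on $\Sigma^n$ with values in
$H^*(\Mbar_{g,n})$, for $2g-2+n>0$. It is recalled in Section \ref{curves}. Define a
connected series $V$ by $V_{g,n}=\sum_\mu V_g(\mu)\prod_id(X_i^{\mu_i})$, where
\begin{equation}\label{V0}
V_{0,1}=\phi\,\frac{dx}u,\qquad V_{0,2}=B-\frac{dX_1dX_2}{(X_1-X_2)^2}.
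\end{equation}
For $x=u\log z-t\log(1+z)$ and $y=\log z$ on $\bP^1$ we have $V=C$
(Proposition \ref{three}). This is the mirror curve of $\bC^3$. The mirror curve of
any semi-projective toric Calabi-Yau $3$-orbifold is tame for generic moduli and
weights (Remark \ref{tame}). Fang, Liu and Zong \cite{FLZ} identify its graph sum with
Givental's formula for the equivariant Gromov-Witten theory of the orbifold, and that
formula holds for cohomology classes by \cite{Tel}. So, up to normalization, $V$ is the
series of Gromov-Witten classes with insertions $1/(u-\mu_i\psi_i)$. For $[\bC^3/G]$,
with $G\subset SL_3$ any finite abelian group, these are triple Hurwitz-Hodge classes.
The proofs do not use this interpretation.

\medskip

The other side of the formula has two ingredients. The first is the rubber operator
$S(u)$ of Section \ref{rubber}, which lifts the generating operator of double Hurwitz
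numbers. The second is the value of $C$ at $w=0$,
$$
I(t)=\sum_{g\ge0}\sum_{d\ge1}\frac{(-1)^g\lambda_g}{t-d\psi_1}\,p_d .
$$
Series are multiplied by taking disjoint unions of curves. Put
\begin{equation}\label{L}
L^\pm=\log\big(S(t)\exp(\pm I(t))\big),\qquad
L^\pm_{g,n}=\sum_\mu L^\pm_g(\mu)\prod_id(z_i^{\mu_i}).
\end{equation}
We regard these as forms on the two \emph{model curves}
$$
\Sigma_t^\pm=\bP^1,\qquad x=t\log X,\qquad z=e^y=X(1-X)^{\mp1}.
$$
We will see that the stable $L^\pm_{g,n}$ are rational, with poles only at the point
$q^\pm$, where $X(q^+)=\infty$ and $X(q^-)=\frac12$. Any variable of such a form $L$
can be \emph{paired} with a germ $\eta$ of a holomorphic $1$-form at $q^\pm$, by
$L[\eta]=\Res_{q^\pm}L\int\eta$.

Let $\Sigma$ be tame and let $q\in Q$ have type $\pm$. Choose $t$ and a local
isomorphism $(\Sigma,q)\cong(\Sigma^\pm_t,q^\pm)$ which preserves $dy$ and under which
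the ratio of the two forms $dx$ is $1$ at $q$. This is possible because $y$,
respectively $\sqrt{y-y(q)}$, is a local coordinate on both curves. Denote the objects
coming from the model by $x_q$, $B_q$, $L^q$. Let $\varphi_q=x_q-x$, with the constant
chosen so that $\varphi_q(q)=0$. For $2h-2+m>0$ put
\begin{equation}\label{Lhat}
\widehat L^q_{h,m}=\sum_{l\ge0}\frac1{l!}\,
\pi_*L^q_{h,m+l}[\varphi_qdy,\dots,\varphi_qdy],
\end{equation}
where the last $l$ variables are paired and $\pi$ forgets their markings.

Finally, let $R_{g,n}(z_1,\dots,z_n)$ be the following sum over stable graphs of genus
$g$ with $n$ legs and with vertices labeled by $Q$. A vertex of genus $h$, valence $m$
and label $q$ carries $\widehat L^q_{h,m}$. Its variable at the $i$-th leg is paired
with $B(\cdot,z_i)$. The two variables of an edge with labels $q,q'$ are paired with
$B-\delta_{qq'}B_q$. Define a connected series $R$ by
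$R_{g,n}=\sum_\mu R_g(\mu)\prod_id(z_i^{\mu_i})$, where
\begin{equation}\label{R0}
R_{0,1}=\phi\,dy,\qquad R_{0,2}=B-B_0 .
\end{equation}

\begin{Theorem}\label{main}
For every tame spectral curve the sums {\rm(\ref{Lhat})} are finite, and
$$
\exp V=S(u)^{-1}\exp R
$$
in all genera and all cohomological degrees.
\end{Theorem}

Formula (\ref{MV}) is the degree of this identity for the mirror curve of $\bC^3$.

To prove Theorem \ref{main}, put $K=\log(S(u)\exp V)$ and
$K_{g,n}=\sum_\mu K_g(\mu)\prod_id(z_i^{\mu_i})$. It is enough to establish two
statements:
\begin{itemize}
\item[(a)] the stable $K_{g,n}$ are normalized forms on $\Sigma^n$ with poles only
over $Q$;
\item[(b)] $K_{g,n}$ and $R_{g,n}$ have the same principal parts there.
\end{itemize}
The first one does not require tameness.

\begin{Theorem}\label{regular}
For every spectral curve, $K$ is a connected series with the unstable terms
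{\rm(\ref{R0})}. Its stable terms $K_{g,n}$ extend to meromorphic forms on $\Sigma^n$
without residues or $A$-periods, whose poles lie on the divisors $z_i\in Q$.
\end{Theorem}

For curves which are not tame, Theorem \ref{regular} gives a recursion
(Remark \ref{recursion}), but we do not obtain a closed formula.

We use virtual localization only once, for relative morphisms to $\bP^1$, and without
the obstruction bundle of \cite{LLZ1}. This way of producing relations among classes
goes back to Faber and Pandharipande \cite{FP2} and Graber and Vakil \cite{GV}; see
also \cite{BSS}. Our main point is that these relations are local on the spectral
curve, so that they pass from one curve to all others. For numbers, a similar locality
underlies blobbed topological recursion \cite{BS}. The operators which exhibit it are
cycle-valued versions of the operators $\mathcal A$ of \cite{OP2} and of the quantum
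Hamiltonian densities of \cite{BR}.

Section \ref{curves} defines $V$ and identifies it with $C$ for $\bC^3$.
Section \ref{rubber} expresses $S(u)^{-1}$ through double ramification cycles.
Theorem \ref{regular} is proved in Section \ref{proof2}. Section \ref{initial} treats
the two model curves, and Section \ref{proof1} proves Theorem \ref{main}. In
Section \ref{integrals} we deduce (\ref{MV}). The localization computation is in
Appendix \ref{localization}.

\section{Spectral Curves and Hodge Classes}\label{curves}

\subsection{Gluing}
We use even cohomology with complex coefficients, and we treat $\Mbar_{0,1}$ and
$\Mbar_{0,2}$ as points. Suppose that each vertex of a connected graph with at least
one leg carries a class on the corresponding moduli space. We push their product
forward along the map which glues the curves and stabilizes the result. Thus attaching
a vertex of type $(0,1)$ forgets a marking, and a vertex of type $(0,2)$ is erased.
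Gluing can be done in stages. In every graph sum this push-forward is understood, and a
graph is weighted by the inverse of the order of its automorphism group. The letter
$\pi$ always denotes a forgetful map.

Put $\alpha_{-k}=p_k$ and $\alpha_k=k\,\partial/\partial p_k$ for $k>0$. A class whose
markings are labeled by such symbols acts on series as a normally ordered differential
operator: when a derivative removes a variable, the two corresponding markings are
glued. We also allow \emph{frozen} markings, which have no label and are never glued.
On its own, $\alpha_k$ means the unit class on $\Mbar_{0,2}$ with one frozen marking.

\subsection{The graph sum}
For a $1$-form $\eta$ put $\nabla\eta=d(\eta/dx)$. This is the Lie derivative along
$\partial/\partial x$. Integration by parts gives
\begin{equation}\label{parts}
\Res_oX^{-k}\nabla\eta=\frac ku\Res_oX^{-k}\eta .
\end{equation}
At $\beta\in P$ choose $\zeta$ with $x-x(\beta)=-\zeta^2/2$, and let
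$c=(dy/d\zeta)(\beta)$. For a meromorphic germ $\eta=\sum_j\eta^{(j)}\zeta^jd\zeta$, let
$\PP\eta$ be the part with $j<0$, and let
$$
\langle\eta\rangle=\sum_{k\ge0}(2k-1)!!\,\eta^{(2k)}\psi^k .
$$
Since $\nabla(\zeta^jd\zeta)=(1-j)\zeta^{j-2}d\zeta$, we have
\begin{equation}\label{bracket}
\langle\eta\rangle=\eta^{(0)}-\psi\langle\nabla\eta\rangle .
\end{equation}
Put $\rho(\psi)=\langle dy\rangle/c$ and
$B_\beta=d\zeta_1d\zeta_2/(\zeta_1-\zeta_2)^2$. On $\Mbar_{h,m}$ define
$$
T_{h,m}=c^{2-2h-m}\sum_{l\ge0}\frac1{l!}\,
\pi_*\prod_{j=m+1}^{m+l}\psi_j\big(1-\rho(\psi_j)\big).
$$
The form $V_{g,n}$ is the sum over stable graphs with vertices labeled by $P$, in which
a vertex carries $T_{h,m}$, the $i$-th leg carries $\langle B(\cdot,z_i)\rangle$, and
an edge with labels $\beta,\beta'$ carries
$\langle B-\delta_{\beta\beta'}B_\beta\rangle$. The bracket is applied at each
half-edge, with the $\psi$ class of that half-edge. The form $V_{g,n}$ has poles only
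over $P$, and it has no residues or $A$-periods.

Let $F=(F_{g,n})$ be a family of forms indexed by the stable pairs. Fix $\beta\in P$
and define
\begin{equation}\label{Phi}
\Phi_{g,n+1}(F)=\sum\frac1{m!}\,T_{h,m+1}
\sum_{k\ge0}\frac{(2k+1)!!\,\psi_0^k\,d\zeta_0}{\zeta_0^{2k+2}}\,
\Big\langle\prod_jF_{g_j,|I_j|+|J_j|}(v_{I_j},z_{J_j})\Big\rangle .
\end{equation}
The outer sum runs over stable pairs $(h,m+1)$, partitions of $\{1,\dots,m\}$ into
nonempty blocks $I_j$, distributions $J_j$ of $\{1,\dots,n\}$ among the blocks, and
genera $g_j$. The bracket is applied in $v_1,\dots,v_m$, whose markings are glued to
the markings $1,\dots,m$ of $T_{h,m+1}$. The total genus must be $g$. Factors of type
$(0,1)$ are excluded, and a factor of type $(0,2)$ is $B(v,z)$ or $(B-B_\beta)(v,v')$.
Only forms $F_{g',n'}$ with $2g'+n'<2g+n+1$ occur.

\begin{lemma}\label{loop}
In the variable $z_0$ we have $\PP V_{g,n+1}(z_0,\dots,z_n)=\Phi_{g,n+1}(V)$.
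\end{lemma}

\begin{proof}
A graph contributes a pole at $\beta$ only if leg $0$ sits at a vertex labeled
$\beta$. The principal part of that leg is $\langle B_\beta(\cdot,z_0)\rangle$, which is
the sum over $k$ in (\ref{Phi}). Remove this vertex. Since
$\langle B_\beta(\cdot,v)\rangle$ is purely polar in $v$, applying the bracket in $v$ to
a leg gives exactly the weight of an edge.
\end{proof}

\subsection{Three punctures}
The next computation is Eynard's \cite{Eyn}. We repeat it because we need it for
classes.

\begin{proposition}\label{three}
If $\Sigma=\bP^1$, $x=u\log z-t\log(1+z)$, $y=\log z$ and $uwt\ne0$, then $V=C$.
\end{proposition}

\begin{proof}
The only zero of $dx$ is $\beta=u/w$, and $c^{-2}=uw/t$. The series $\rho$ is the
normalized stationary phase expansion of
$\int_0^\infty e^{x/\psi}dy=\Gamma(u/\psi)\Gamma(w/\psi)/\Gamma(t/\psi)$. By Stirling's
formula, with $\mathsf B_{2k}$ the Bernoulli numbers,
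$$
\rho(\psi)=\exp\sum_{k\ge1}\frac{\mathsf B_{2k}}{2k(2k-1)}
\big(u^{1-2k}+w^{1-2k}-t^{1-2k}\big)\psi^{2k-1}.
$$
The vector field $\partial/\partial x$ is holomorphic away from $\beta$. Put
$\theta=\nabla dy/c$. Comparing principal parts gives
$\theta(z)=(B(\cdot,z)/d\zeta)(\beta)$ and
\begin{equation}\label{split}
(\nabla_1+\nabla_2)B=\theta(z_1)\theta(z_2).
\end{equation}
By (\ref{bracket}), $\rho=1-\psi\langle\theta\rangle$. Apply the bracket to
(\ref{split}), first in one variable and then in the other, and use (\ref{bracket}).
The weights of a leg and of an edge come out as
$$
\frac{\rho(\psi)}{1-\psi\nabla}\,\theta,\qquad
\frac{1-\rho(\psi)\rho(\psi')}{\psi+\psi'} .
$$
The exponentiated form of Mumford's formula for $\mathrm{ch}(\bE)$ \cite{Mum,FP1} is the
graph sum with these edges, with legs $\rho(\psi)$, and with vertices
$c^{2h-2+m}T_{h,m}$. Hence
$$
V_{g,n}=c^{2-2g-2n}\,
\frac{\Lambda_g^\vee(u)\Lambda_g^\vee(w)\Lambda_g^\vee(-t)}{(-uwt)^g}
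\prod_i\frac{\nabla_i}{1-\psi_i\nabla_i}\,dy_i .
$$
Now use (\ref{parts}) and $\Res_oX^{-k}dy=\binom{kt/u}k$. The unstable cases follow in
the same way from $\nabla V_{0,1}=dy-dx/u$ and from (\ref{split}).
\end{proof}

Replace $z$ by $z/t$ and let $t\to\infty$. For the \emph{Lambert curve}
$x=u\log z-z$, $y=\log z$ we obtain
\begin{equation}\label{lambert}
V_g(\mu)=u^{n-1}\Lambda_g^\vee(u)
\prod_{i=1}^n\frac{(\mu_i/u)^{\mu_i}}{\mu_i!\,(u-\mu_i\psi_i)} .
\end{equation}

\section{Moduli Spaces of Rubber Morphisms}\label{rubber}

\subsection{The rubber operator}
Let $\Mbar^\sim(\nu,\mu)$ be the moduli space of relative stable morphisms to an
unparametrized $\bP^1$, with ordered markings of contact orders $\nu$ over $0$ and
$\mu$ over $\infty$ \cite{Li,GV}. The domain may be disconnected and of any genus. A
connected component of genus $0$ with two markings is a \emph{cylinder}. All other
components are called \emph{stable}, and there is at least one of them. Let
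$\Psi_0,\Psi_\infty$ be the cotangent classes of the target, and let $\st$ be the map
which stabilizes the domain. For a class $\gamma$ with markings labeled by
$p_\nu=\prod_jp_{\nu_j}$, define
\begin{equation}\label{S}
S(u)(\gamma\,p_\nu)=\gamma\,p_\nu+\prod_j\nu_j\sum_{n}\frac1{n!}\sum_\mu
\Big(\gamma\circ\st_*\frac{[\Mbar^\sim(\nu,\mu)]^\vir}{-u-\Psi_0}\Big)p_\mu ,
\end{equation}
where $\circ$ is gluing along the markings $\nu$.

For connected domains, $\st_*$ of the virtual class is the double ramification cycle
$\DR_h(b_0,\dots,b_m)$. The sign of $b_i$ records the side, and $\sum b_i=0$. We use
four standard facts of rubber calculus.
\begin{itemize}
\item[(S1)] On a divisor where the target splits into two levels in a prescribed way,
the virtual class is glued from the virtual classes of the levels. The multiplicity is
the product of the contact orders at the nodes \cite{Li}.
\item[(S2)] $\Psi_0+\Psi_\infty$ is the sum of all these divisors \cite{Kat}.
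\item[(S3)] Let $*$ be a marking of contact order $d$ over $0$ on a stable component.
Then $\Psi_0-d\,\st^*\psi_*$ is the sum of the divisors on which $*$ lies on a cylinder
of its level. The same holds over $\infty$.
\item[(S4)] $\st_*$ of the virtual class vanishes if there are two or more stable
components. A cylinder of degree $d$ contributes the factor $1/d$.
\end{itemize}
For (S3) and (S4) see \cite[Section 2.2]{BSSZ}. The multiplicities in (S3) are computed
there locally at each divisor, whether or not the levels are connected.

Define an operator with one frozen marking, numbered $0$, by
\begin{multline*}
\mathcal V(a;z)=a^{-2}+a^{-1}\sum_{b\ne0}z^b\alpha_b\\
+\sum_{2h-1+m>0}\frac1{m!}\sum_{b_1,\dots,b_m\ne0}
\frac{\DR_h(-\sum b_j,b_1,\dots,b_m)}{1-a\psi_0}\,
z^{\sum b_j}:\!\alpha_{b_1}\cdots\alpha_{b_m}\!:\,.
\end{multline*}

\begin{proposition}\label{conj}
For $k\ne0$ and $a=k/u$ we have $S(u)\alpha_kS(u)^{-1}=a\,[z^k]\mathcal V(a;z)$.
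\end{proposition}

\begin{proof}
Let $k=-d<0$. In $S\alpha_k$ the frozen marking becomes a marking $*$ of contact order
$d$ over $0$, weighted by $d$. The terms in which it is not on a stable rubber
component add up to $\alpha_kS$. In the other terms write
$$
\frac d{-u-\Psi_0}=\frac a{1-a\psi_*}\Big(1+\frac{\Psi_0-d\psi_*}{-u-\Psi_0}\Big).
$$
By (S1) and (S3) they add up to $\frac a{1-a\psi_*}\mathcal D\,S$. Here $\mathcal D$ is
the operator given by the rubber classes without $\Psi$ in which $*$ lies on a stable
component. By (S4) all other components are cylinders, so
$\mathcal D=\sum\frac1{m!}\DR_h(-k,b):\!\alpha_{b_1}\cdots\alpha_{b_m}\!:$, summed over
$\sum b_j=k$. This is the claim for $k<0$.

By (S1), (S2) and the identity
$$
\frac1{u-\Psi_\infty}+\frac1{-u-\Psi_0}
+\frac{\Psi_0+\Psi_\infty}{(u-\Psi_\infty)(-u-\Psi_0)}=0,
$$
the inverse $S^{-1}$ is given by (\ref{S}) with denominator $u-\Psi_\infty$. For $k>0$,
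the argument above applied over $\infty$ gives
$\alpha_kS^{-1}=S^{-1}a[z^k]\mathcal V(a;z)$.
\end{proof}

\subsection{The local vertex}
We need three properties of double ramification cycles.
\begin{itemize}
\item[(D1)] $\DR_h(-\sum b_j,b_1,\dots,b_m)$ is a polynomial in $b_1,\dots,b_m$. This
is due to Pixton and Zagier; see \cite{Spe}.
\item[(D2)] If $2h-2+m>0$, its push-forward under the map forgetting the last marking
is divisible by $b_m^2$. See \cite[Theorem 7.1(a)]{BMP} and \cite{BLS}.
\item[(D3)] Its restriction to a divisor of curves with a rational tail is pulled back
from the genus $h$ side. There it is the double ramification cycle in which the orders
on the tail have been added together. This is read off from Pixton's formula
\cite{JPPZ}.
\end{itemize}
For functions $f_1,\dots,f_m$ of $y$, let $\DR_h[f_1,\dots,f_m]$ be the result of
applying the polynomial in (D1) to $f_1\cdots f_m$, with $b_j$ acting as $d/dy$ on
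$f_j$. For $2h-1+m>0$ put
$$
G_h[f_1,\dots,f_m]=\frac1{1-a\psi_0}\sum_{l\ge0}\frac1{l!}\,
\pi_*\DR_h[f_1,\dots,f_m,\underbrace{-x,\dots,-x}_{l}]
$$
on $\Mbar_{h,m+1}$. In the unstable cases put $G_0[\,]=a^{-2}$ and $G_0[f]=f/a$. The
terms with $l>h$ vanish for degree reasons. By (D2), $G_h$ involves only the second and
higher derivatives of $x$ with respect to $y$. It is therefore defined globally on
$\Sigma$.

\begin{lemma}\label{string}
If $x$ is replaced by $x-\sigma\varphi$, then
$$
(\partial_\sigma+a\varphi)\,G_h[f_1,\dots,f_m]=\pi_*G_h[f_1,\dots,f_m,\varphi].
$$
\end{lemma}

\begin{proof}
The unstable cases are immediate. Otherwise write $G_h=U_h/(1-a\psi_0)$. Let $D$ be the
divisor where marking $0$ and the last marking lie alone on a rational tail. Then
$$
\frac1{1-a\psi_0}=\frac{1+aD}{1-a\pi^*\psi_0}.
$$
By definition $\pi_*U_h[f,\varphi]=\partial_\sigma U_h[f]$. It remains to see that
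$U_h[f,\varphi]|_D=\varphi\,U_h[f]$. The pull-back of $D$ to the space with $l$ more
markings is the sum of the divisors on which some of them join the tail. By (D3), such
a divisor contributes zero to the push-forward unless none of them does. The remaining
divisor gives $\varphi\,U_h[f]$.
\end{proof}

\subsection{The transform}\label{transform}
Let $N=(N_{g,n})$ be a family of symmetric forms with values in $H^*(\Mbar_{g,n})$,
indexed by the stable pairs. Consider connected graphs of genus $g$ with $n$ numbered
\emph{white} vertices, each having one leg, and any number of stable \emph{black}
vertices without legs. No edge has two black ends. We weight such a graph as follows.
\begin{itemize}
\item The $i$-th white vertex carries $a_iG_h\,dy$ at the point $z_i$, with $a=a_i$.
Its leg is the marking $0$ of $G_h$.
\item A black vertex carries $N_{h,m}$.
\item An edge between two different white vertices carries $B$, and a loop carries
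$B-B_0$.
\end{itemize}
Each variable of $N$, $B$ or $B-B_0$ is divided by $dy$ and inserted into the adjacent
argument of $G_h$. For $(g,n)\ne(0,1)$ the sum over graphs is finite and polynomial in
the $a_i$. Write the powers of $a_i$ on the left and replace $a_i$ by $\nabla_i$. Call
the result $\Theta_{g,n}(N)$. We have $\Theta_{0,2}=B$. Additivity of the Euler
characteristic shows that for stable $(g,n)$
\begin{equation}\label{triangular}
\Theta_{g,n}(N)=N_{g,n}+\Theta_{g,n}(N'),
\end{equation}
where $N'$ retains only the forms $N_{g',n'}$ with $2g'+n'<2g+n$.

\begin{proposition}\label{wick}
Let $N$ be a connected series whose forms, in the coordinate $z$, have the unstable
terms {\rm(\ref{R0})}. Then $S(u)^{-1}\exp N=\exp F$ for a connected series $F$. The
forms of $F$, in the coordinate $X$, have the unstable terms {\rm(\ref{V0})} and the
stable terms $\Theta_{g,n}(N)$. Every connected series with the unstable terms
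{\rm(\ref{V0})} arises from exactly one such $N$.
\end{proposition}

\begin{proof}
The operator $S$ preserves $|\mu|$ and is the identity on terms without variables. By
Proposition \ref{conj}, for $k_i\ne0$ and $a_i=k_i/u$,
$$
\alpha_{k_1}\cdots\alpha_{k_n}S^{-1}\exp N\,\big|_{p=0}
=\prod_{i=1}^na_i[z_i^{k_i}]\mathcal V(a_i;z_i)\,\exp N\,\big|_{p=0}.
$$
Expand the right side by Wick's rule, with one white vertex for each $\mathcal V$. The
weights are multiplicative over connected components, so $S^{-1}\exp N$ is the
exponential of a connected series.

A contraction of two white vertices gives $\sum_{b>0}b(z_i/z_j)^b=B_0/dy_idy_j$,
expanded in $|z_1|\ll\dots\ll|z_n|$. Together with the vertices $N_{0,2}$, this produces
the edges $B$ and the loops $B-B_0$. A vertex $N_{0,1}$ inserts $\phi$ into a white
vertex and forgets the marking. Apply Lemma \ref{string} to $x=uy-\sigma\phi$ and take
the Taylor series of $e^{a\sigma\phi}G_h$ at $\sigma=0$. It shows that the sum over any
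number of these insertions is $e^{a\phi}G_h$. Now $z^{-k}e^{a\phi}=X^{-k}$. By
(\ref{parts}), the connected part of genus $g$ is therefore the iterated residue at $o$
of $\prod_iX_i^{-k_i}\,\Theta_{g,n}(N)$, provided $(g,n)\ne(0,1)$.

This residue vanishes if some $k_i=0$. Indeed, in the variable $z_i$ each term is exact
or depends on $z_i$ only through one variable of $B$ or $N$. These residues determine
the expansion of $\Theta_{g,n}(N)$. So it equals $F_{g,n}$ in the stable range and
$F_{0,2}+dX_1dX_2/(X_1-X_2)^2$ for $(g,n)=(0,2)$. For $(0,1)$ we get
$kF_0(k)=\frac uk\Res_oX^{-k}dy$, which agrees with (\ref{V0}).

In particular each stable $\Theta_{g,n}(N')$ is a power series. So, given $F$, equation
(\ref{triangular}) can be solved uniquely for $N$ by induction.
\end{proof}

We will also use graphs with \emph{sources}. A source is an additional leg which carries
a germ of a $1$-form $\eta$. When it is attached to a white vertex, it inserts $\eta/dy$
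into $G_h$. We list the sources in square brackets.

For the family $x-\sigma\varphi$, the derivative of a form in $m$ variables at fixed
values of $x-\sigma\varphi$ is
$$
\delta=\partial_\sigma+\sum_{i=1}^m\nabla_i\circ\varphi(z_i).
$$
It commutes with each $\nabla_i$. So Lemma \ref{string} has the following consequence.

\begin{lemma}\label{variation}
Keep $y$, the edge weights, the black vertices and the sources fixed. Then $\delta$
acts on the transform by adding a source $\varphi\,dy$ at one of the white vertices and
forgetting its marking. \qed
\end{lemma}

\section{Proof of Theorem \ref{regular}}\label{proof2}

\subsection{Analytic continuation}\label{continuation}
By Proposition \ref{wick}, $K$ is connected, has the unstable terms (\ref{R0}), and
satisfies
\begin{equation}\label{KV}
K_{g,n}=V_{g,n}-\Theta_{g,n}(K').
\end{equation}
We argue by induction on $2g+n$. The right side is meromorphic on $\Sigma^n$. Its poles
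can lie only on the diagonals, over $P\cup Q$, and over the common simple poles of $dx$
and $dy$. The diagonals are irreducible and pass through $(o,\dots,o)$, where $K_{g,n}$
is a power series. So they are not poles.

As a form in $z_1$, each term of $\Theta_{g,n}(K')$ is of one of two kinds. Either it
is $\nabla_1^k\eta$ with $k\ge1$, or it depends on $z_1$ only through one variable of
$B$ or $K'$. Neither kind has residues or $A$-periods.

At a common simple pole, take a coordinate $\xi$ with $dy=e\,d\xi/\xi$. The operator
$d/dy$ preserves holomorphic functions, and $dx/dy$ is holomorphic. The weight of a
loop, divided by $dy_1dy_2$, is a holomorphic function of $\xi_1,\xi_2$ plus a function
of $y_1-y_2$ which is regular at $0$. So $\eta$ has at most a simple pole, and
$\nabla_1^k\eta$ is holomorphic. Terms of the second kind are holomorphic there by
induction.

It remains to exclude poles over $P$.

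\subsection{The local identity}
Fix germs $x,y$ at a simple zero $\beta$ of $dx$ with $dy(\beta)\ne0$. Let
$\Theta^0_{g,m}[\eta_1,\dots,\eta_r]$ be the transform with $B=B_0$, no black vertices,
and $r$ holomorphic sources. For example, $\Theta^0_{0,1}[\eta]=\eta$. Define
$$
E_g[\eta_1,\dots,\eta_r]
=\PP\Theta^0_{g,1}[\eta_1,\dots,\eta_r]-\Phi_{g,r+1}(\Theta^0).
$$
In the last term the sources take the place of $z_1,\dots,z_r$ in (\ref{Phi}), and the
bracket is applied to the expansion in $|v_1|\ll\dots\ll|v_m|$. The expression $E_g$ is
multilinear and involves finitely many Taylor coefficients of the $\eta_j$. Once $c$ is
fixed, it is a polynomial in finitely many Taylor coefficients of $x$ as a function
of $y$.

\begin{lemma}\label{defect}
Suppose that the forms $N$ have no poles over $\beta$ or on the diagonals. Then
$\PP\Theta_{g,n+1}(N)-\Phi_{g,n+1}(\Theta(N))$ is given by the graph sum for
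$\Theta_{g,n+1}(N)$ in which the white vertex at $z_0$ carries $E_h$.
\end{lemma}

\begin{proof}
The first term gives the first term of $E_h$ by definition. In the second term, expand
every factor $\Theta(N)$ into graphs. On an edge between two of the white vertices
$v_1,\dots,v_m$, write $B=B_0+(B-B_0)$. Form the subgraph consisting of the vertex
$T_{h,m+1}$, these $m$ white vertices, and the edges $B_0$ between them. Every other
half-edge at this subgraph carries a form holomorphic at $\beta$. It is a variable of
$B-B_0$, of $B(\cdot,z_i)$ or of $N$, and it may be attached to any of the $v_j$. Fix
the rest of the graph and sum over the subgraph, including the subtracted terms
$B_\beta$. The result is $\Phi(\Theta^0)$ with these half-edges as sources.
\end{proof}

\begin{proposition}\label{local}
For all germs $x,y$ as above, every $E_g$ vanishes.
\end{proposition}

\begin{proof}
Consider first the Lambert curve. Its stable forms $K_{g,n}$ are polynomial in $z$, by
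Lemma \ref{cap}, so Lemma \ref{defect} applies to them. By Lemma \ref{loop} the
resulting graph sum is zero. Loops contribute nothing, because $B=B_0$. So the sum
consists of
$$
E_g[B(\cdot,z_1),\dots,B(\cdot,z_n)]
$$
and of terms containing some $E_h$ with $r$ arguments, where $2h+r<2g+n$. By induction
the displayed term vanishes. The Taylor coefficients of $B(\cdot,z)$ at $\beta$ are
linearly independent forms in $z$, since their poles have different orders. Thus the
germs $B(\cdot,z)$ span the jets of any finite order, and $E_g=0$ for the Lambert curve.

On the Lambert curve $c^{-2}=u$ is an arbitrary nonzero number. So after translating
$x$ and $y$, any germ has the form $x-\varphi$, where $x$ is a Lambert germ and
$\varphi$ vanishes to third order. We claim that along the family $x-\sigma\varphi$, in
the corresponding coordinate $\zeta$,
\begin{equation}\label{dE}
\partial_\sigma E_g[\eta_1,\dots,\eta_r]=\pi_*E_g[\eta_1,\dots,\eta_r,\varphi\,dy].
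\end{equation}
The derivative at fixed $\zeta$ is $\delta$, and $c$ and $B_\beta$ are constant. By
Lemma \ref{variation}, differentiating the factors $\Theta^0$ gives all terms on the
right except those in which the new source forms a factor
$\Theta^0_{0,1}[\varphi\,dy]=\varphi\,dy$ by itself. By (\ref{bracket}),
$$
\partial_\sigma\big(-\psi\langle dy\rangle\big)
=-\psi\langle\nabla(\varphi\,dy)\rangle=\langle\varphi\,dy\rangle .
$$
Hence $\partial_\sigma T_{h,m}=\pi_*(T_{h,m+1}\langle\varphi\,dy\rangle)$. The class
$\langle\varphi\,dy\rangle$ is divisible by $\psi$, so in a product with it the other
$\psi$ classes may be replaced by their pull-backs. This accounts for the remaining
terms, except those in which the vertex $T$ has type $(0,3)$. These vanish, because
$\psi=0$ on $\Mbar_{0,3}$. This proves (\ref{dE}).

By (\ref{dE}), all derivatives of $E_g$ vanish at $\sigma=0$. As $E_g$ is a polynomial
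in $\sigma$, it vanishes at $\sigma=1$.
\end{proof}

\subsection{Final step}
Return to an arbitrary spectral curve and let $\beta\in P$. Let $K'$ be the truncation
in (\ref{KV}) for the pair $(g,n+1)$. By induction it has no poles over $\beta$. The
forms $\Theta(K')$ and $V$ agree in the range which enters $\Phi_{g,n+1}$. By
Lemma \ref{defect}, Proposition \ref{local} and Lemma \ref{loop},
$$
\PP\Theta_{g,n+1}(K')=\Phi_{g,n+1}(V)=\PP V_{g,n+1}.
$$
So $K_{g,n+1}$ has no pole at $z_0=\beta$, and by symmetry none in the other variables.
Theorem \ref{regular} is proved. \qed

\begin{remark}\label{recursion}
Thus $V_{g,n}$ is, in $z_1$, the normalized form with poles only on $P$ and with the
same principal parts there as $\Theta_{g,n}(K')$. Together with (\ref{KV}), this
computes $V$ and $K$ from double ramification cycles on every spectral curve.
\end{remark}

\section{Initial Condition}\label{initial}

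\begin{proposition}\label{model}
The stable forms $L^\pm_{g,n}$ are rational on $\Sigma^\pm_t$, with poles only over
$q^\pm$. The forms $\Theta_{g,n}(L^\pm)$ have no poles over $q^\pm$.
\end{proposition}

\begin{proof}
On $\Sigma^\pm_t$ we have $\phi=\mp t\log(1-X)$. So $\pm I(t)$ has the unstable terms
(\ref{V0}) of this curve. By Proposition \ref{wick}, the stable forms
$\Theta_{g,n}(L^\pm)$ are those of $\pm I(t)$. They vanish for $n\ge2$. For $n=1$ the
coefficients are polynomial in $d$, so the only pole is $X=1$. This proves the second
statement.

For the first, consider for small $\varepsilon\ne0$ the spectral curve
$$
x=t\log\xi-\varepsilon\log(1-\xi),\qquad y=\log\xi\mp\log(1-\xi).
$$
Its set $Q$ is the single point $\xi=\infty$, respectively $\xi=\frac12$. By
Theorem \ref{regular} its forms $K^\varepsilon_{g,n}$ have poles only there. By
(\ref{KV}) and induction, the orders of these poles are bounded independently of
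$\varepsilon$. So $K^\varepsilon_{g,n}$ stays in a fixed finite-dimensional space of
forms, and it suffices to show that $V^\varepsilon\to\pm I(t)$ coefficientwise as
$\varepsilon\to0$. For the unstable terms this is clear.

We have $dy=\gamma\,d\xi/\xi\pm dx/\varepsilon$, where $\gamma=1\mp t/\varepsilon$.
Adding a multiple of $dx$ to $dy$ does not change the graph sum, because
$\langle dx\rangle=0$. Multiplying $dy$ by $\gamma$ multiplies $V_{g,n}$ by
$\gamma^{2-2g-n}$. So Proposition \ref{three} gives, with $w=\varepsilon-t$,
$$
V^\varepsilon_g(\mu)=\frac{(-1)^g(tw)^{n-1}}{\varepsilon\,(\varepsilon\mp t)^{2g-2+n}}\,
\Lambda_g^\vee(t)\Lambda_g^\vee(w)\Lambda_g^\vee(-\varepsilon)
\prod_i\binom{\mu_i\varepsilon/t}{\mu_i}\frac{(-1)^{\mu_i}}{t-\mu_i\psi_i}.
$$
Since $(-1)^d\binom{d\varepsilon/t}d=-\varepsilon/t+O(\varepsilon^2)$, the limit is zero
for $n\ge2$. For $n=1$, Mumford's relation
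$\Lambda_g^\vee(t)\Lambda_g^\vee(-t)=(-1)^gt^{2g}$ shows that the limit is
$\pm(-1)^g\lambda_g/(t-\mu_1\psi_1)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

\subsection{Sum over graphs}
Suppose that for each $q\in Q$ we are given symmetric stable forms $N^q_{h,m}$ on the
model curve, with poles only over $q$. Let $R(N)$ be the graph sum defining $R$, with
$N^q$ in place of $\widehat L^q$. Near $q$, let $\Theta^q_g[\eta_1,\dots,\eta_r]$ be the
transform $\Theta_{g,1}(N^q)$, formed with $B_q$ in place of $B$ and with $r$
holomorphic sources. Here a source may also be attached to a black vertex, by the
pairing.

\begin{lemma}\label{cluster}
For $z_0$ near $q$, the form $\Theta_{g,n+1}(R(N))$ is a sum over connected graphs with
one distinguished vertex. This vertex carries some $\Theta^q_h$ at $z_0$, with arguments
holomorphic at $q$, and its loops carry $B-B_q$. The other vertices are the white
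vertices at $z_1,\dots,z_n$ and stable vertices carrying the forms $N^{q'}$.
\end{lemma}

\begin{proof}
Substitute the graph sum $R(N)$ into $\Theta$. Pairing $N^q$ with $B_q(\cdot,z_0)$
returns $N^q(z_0)$, since $N^q$ has no other pole on the model curve. So an edge from
the white vertex at $z_0$ to a vertex labeled $q$ has weight
$$
N^q[B(\cdot,z_0)]=N^q(z_0)+N^q[(B-B_q)(\cdot,z_0)].
$$
Call the first summand a direct edge. Split the loops at $z_0$ as
$(B_q-B_0)+(B-B_q)$. Form the subgraph consisting of the white vertex at $z_0$, its
loops $B_q-B_0$, the direct edges, and the vertices at their ends. Every other half-edge
at this subgraph carries a variable of $B-B_q$, or a variable of $B$ whose second
variable is away from $q$. It may be attached to any vertex of the subgraph. Summing
over the subgraph gives $\Theta^q_h$ with these half-edges as sources.
\end{proof}

\subsection{Changing the potential}

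\begin{proposition}\label{atq}
The sums {\rm(\ref{Lhat})} are finite. For $N^q=\widehat L^q$ and the function $x$ of
$\Sigma$, all forms $\Theta^q_g[\eta_1,\dots,\eta_r]$ are holomorphic at $q$.
\end{proposition}

\begin{proof}
Write $\varphi=\varphi_q$. Consider the family $x_q-\sigma\varphi$, and let $N^\sigma$
be the sum (\ref{Lhat}) with $\sigma\varphi$ in place of $\varphi$. For now $\sigma$ is
a formal variable. We show that the corresponding forms $\Theta^q_g[\eta]$ are
holomorphic modulo $\sigma^k$, by induction on $k$.

For $\sigma=0$, apply Lemma \ref{cluster} to the model curve, with its single point
$q^\pm$ in place of $Q$. There $B=B_q$, so $R(L^q)=L^q$ and the loops vanish. The sum
consists of $\Theta^q_g[B_q(\cdot,z_1),\dots,B_q(\cdot,z_n)]$ and of terms containing
some $\Theta^q_h$ with $r$ arguments, where $2h+r<2g+n$. By Proposition \ref{model} the
sum is holomorphic at $z_0=q$. As in the proof of Proposition \ref{local}, it follows
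that every $\Theta^q_g[\eta]$ is holomorphic. This is the case $k=1$.

Assume the statement modulo $\sigma^k$. Since
$$
\Theta^q_0[\eta_1,\eta_2]=N^\sigma_{0,3}[\eta_1,\eta_2]+\nabla(\eta_1\eta_2/dy),
$$
the form $N^\sigma_{0,3}$ has at most double poles modulo $\sigma^k$. As $\varphi\,dy$
vanishes at $q$, we get $N^\sigma_{0,3}[\varphi\,dy]\equiv0$. For stable $(h,m)$ we have
$\partial_\sigma N^\sigma_{h,m}=\pi_*N^\sigma_{h,m+1}[\varphi\,dy]$. Combining these two
facts with Lemma \ref{variation} gives
$$
\partial_\sigma\Theta^q_g[\eta]+\nabla\big(\varphi\,\Theta^q_g[\eta]\big)
\equiv\pi_*\Theta^q_g[\eta,\varphi\,dy]\pmod{\sigma^k}.
$$
At points of both types $\partial/\partial x$ is holomorphic, so $\nabla$ preserves
holomorphic forms. The statement modulo $\sigma^{k+1}$ follows.

By (\ref{triangular}), holomorphy expresses the principal part of
$N^\sigma_{g,r+1}[\eta_1,\dots,\eta_r]$, and hence this form itself, through the
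$N^\sigma_{h,m}$ with $2h+m<2g+r+1$. The expression involves finitely many Taylor
coefficients of the $\eta_j$, of $\varphi$, and of the vector field
$\partial/\partial(x_q-\sigma\varphi)$. These last coefficients are polynomial in
$\sigma$, because $d\varphi/dx_q$ vanishes at $q$. By induction each $N^\sigma_{h,m}$ is
a polynomial in $\sigma$. So (\ref{Lhat}) is a finite sum, and we may put $\sigma=1$.
\end{proof}

\subsection{Final step}
By Lemma \ref{cluster} and Proposition \ref{atq}, $\Theta_{g,n}(R)$ has no poles over
$Q$. The series $K$ and $R$ have the same unstable terms. Assume that
$K_{g',n'}=R_{g',n'}$ for $2g'+n'<2g+n$. Then (\ref{triangular}) gives
$$
K_{g,n}-R_{g,n}=V_{g,n}-\Theta_{g,n}(R).
$$
The right side has no poles over $Q$. By Theorem \ref{regular} and the definition of
$R$, the left side has no other poles, and its $A$-periods vanish. Hence it is zero.
Thus $K=R$, and Theorem \ref{main} is proved. \qed

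\begin{remark}\label{tame}
A mirror curve is the compactification of $\{H(z,Y)=0\}\subset(\bC^*)^2$. Choose the
coordinates so that $z$ has a simple zero at $o$ and $Y(o)\ne0,\infty$, and put
$y=\log z$, $x=u\log z-t\log Y$. Let $(u,t)$ be generic, and let $H$ be generic with the
given Newton polygon. Then $dx$ has a simple pole at every puncture, and it has simple
zeros at which $dy\ne0$. The equations $H=\partial_YH=\partial_Y^2H=0$ impose three
independent conditions, unless $H$ is linear in $Y$ up to a monomial, in which case $dy$
has no zeros. So the zeros of $dy$ in the torus are simple. At a puncture where
$z\ne0,\infty$ we have $dy\ne0$, because a lattice polygon contains a lattice point at
lattice distance one from each edge. Hence the curve is tame.
\end{remark}

\section{Hodge Integrals}\label{integrals}

We now deduce (\ref{MV}) from Theorem \ref{main}. Take $x=u\log z-\log(1+z)$ and
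$y=\log z$. Then $V=C$, with $t=1$ and $1/u=\tau+1$. The set $Q$ is $\{-1\}$, and its
model is $\Sigma_1^+$, in the same coordinate $z$. Since $B_q=B$, graphs with edges do
not contribute. So $R_{g,n}=\widehat L^q_{g,n}$, with $\varphi_q=(1-u)\log(-z)$.

On a rubber space of virtual dimension $r-1$, the integral of $\Psi_0^{r-1}$ is $1/r!$
times the double Hurwitz number with $r$ simple branch points and ordered markings
\cite[Section 5]{LLZ2}. By the character formula for Hurwitz numbers, $S(u)$ acts on
degrees by $s_\nu\mapsto e^{-\kappa_\nu\hbar/2u}s_\nu$. Write $[d]=2\sinh(d\hbar/2)$. By
\cite[Theorem 2]{FP1} and the Cauchy identity, as in \cite[Section 2]{LLZ1},
$$
\exp(\deg I(1))=\exp\sum_{d\ge1}\frac{p_d}{d[d]}
=\sum_\nu\frac{e^{\kappa_\nu\hbar/4}}{\prod_\square[h(\square)]}\,s_\nu .
$$
Apply $S(1)$. Transposing $\nu$ changes the sign of $\kappa_\nu$ and corresponds to
$p_d\mapsto(-1)^{d-1}p_d$. Therefore
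\begin{equation}\label{degL}
\exp(\deg L^+)=\sum_\nu\frac{e^{-\kappa_\nu\hbar/4}}{\prod_\square[h(\square)]}\,s_\nu
=\exp\sum_{d\ge1}\frac{(-1)^{d-1}p_d}{d[d]}.
\end{equation}
So the integral of $L^+_{g,n}$ over $\Mbar_{g,n}$ vanishes for $n\ge2$. The terms of
(\ref{Lhat}) with $l>0$ then integrate to zero, and $\deg R=\deg L^+$. Applying
$S(u)^{-1}$ to (\ref{degL}) multiplies $s_\nu$ by $e^{(\tau+1)\kappa_\nu\hbar/2}$. The
result is (\ref{MV}).

\begin{remark}
The terms of (\ref{Lhat}) with $l>0$ are invisible in (\ref{MV}), but they cannot be
dropped from Theorem \ref{main}. Let $g\ge2$ and $\mu=(1)$. Every term of $K_g(1)$ which
involves a rubber class is supported on the boundary or has dimension at most
$2g-1<3g-2$. So the component of $R_g(1)=K_g(1)$ in $H^0(\Mbar_{g,1})$ is that of
$C_g(1)$, namely $u^{g-2}(1-u)^g$. The term $l=0$ does not depend on $u$.
\end{remark}

\appendix
\section{Localization}\label{localization}

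\begin{lemma}\label{cap}
For the Lambert curve and stable $(g,n)$, we have $K_g(\mu)=0$ whenever $|\mu|\ge g$.
\end{lemma}

\begin{proof}
Let $\Mbar_g(\bP^1,\mu)$ be the moduli space of stable morphisms with connected domain
to $\bP^1$ relative to $\infty$, with $n$ ordered markings of contact orders $\mu$. Let
$\bC^*$ act with tangent weight $u$ at $0$. We use relative virtual localization
\cite{GV}; the weights are listed in \cite[Appendix A]{LLZ1}.

Consider a vertex over $0$ of genus $h$, with edges of degrees $\nu_1,\dots,\nu_m$.
Together with these edges and their automorphisms, it contributes
$$
\frac{\Lambda_h^\vee(u)}u\prod_{j=1}^m
\frac u{u/\nu_j-\psi_j}\cdot\frac{(\nu_j/u)^{\nu_j}}{\nu_j!}\cdot\frac1{\nu_j}.
$$
By (\ref{lambert}) this is $V_h(\nu)$, also in the unstable cases. If the target is
expanded, the part over $\infty$ contributes the product of all edge degrees times
$[\Mbar^\sim(\nu,\mu)]^\vir/(-u-\Psi_0)$. Comparing with (\ref{S}), we find that
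$\st_*[\Mbar_g(\bP^1,\mu)]^\vir$ is the corresponding connected term of $S(u)\exp V$.
That term is $K_g(\mu)$.

The torus acts trivially on $\Mbar_{g,n}$, so this equivariant push-forward is a
polynomial in $u$. The virtual dimension is $2g-2+n+|\mu|$. Hence the push-forward has
equivariant codimension $g-1-|\mu|$, and it vanishes when this number is negative.
\end{proof}

\end{document}
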